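\documentclass[12pt,a4paper]{article}
\usepackage[english]{babel}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,lmodern,indentfirst}
\usepackage[margin=20mm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\begin{center}
{\LARGE Long-Range Ising Chains: Tilings, Conformal Invariance\\[2mm] and Non-Gaussian Scaling Limits}
\vskip.5cm
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that the ferromagnetic Ising chain with couplings $|x-y|^{-\alpha}$ is asymptotically conformally invariant at its critical temperature, in the whole region $1<\alpha<2$. The rescaled spin correlations form a precompact family, and each of their limits is covariant under all M\"obius transformations, with scaling dimension $1-\alpha/2$. For $3/2<\alpha<2$ we also prove that none of these limits is Gaussian. The proofs use neither a small parameter nor an exact solution. The main step is a lattice version of the $g$-theorem of quantum field theory. We place the chain on a circle and show, by a chessboard estimate, that the finite-size correction to the free energy is almost convex in the number of spins. This correction is bounded, so the estimate must be almost an equality, and the case of equality provides the missing symmetry.
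\end{abstract}

\section{Introduction}

At a continuous phase transition, a lattice system is expected to acquire symmetries at large distances that its Hamiltonian does not have. Polyakov \cite{Pol} predicted that they form the conformal group, and this hypothesis underlies much of the modern theory of critical phenomena. It has been verified in few cases. In this paper we prove it for the long-range Ising chain, or \emph{Dyson model}, with formal Hamiltonian
\begin{equation}\label{ham}
H=-\sum_{x<y}\frac{\sigma_x\sigma_y}{|x-y|^{\alpha}},\qquad \sigma\in\{-1,+1\}^{\Z},\quad 1<\alpha<2 .
\end{equation}

The low-temperature phase of long-range ferromagnets is well understood. Dyson \cite{Dys} showed that \eqref{ham} has a phase transition, and Fr\"ohlich and Spencer \cite{FS} treated $\alpha=2$ with multiscale contours. Their method was adapted to smaller exponents in \cite{CFMP,ABCW}. Affonso, Bissacot, Endo and Handa \cite{ABEH} carried it to all dimensions $d\geq2$ and all $\alpha>d$, and a convergent cluster expansion for the chain is given in \cite{BC}. At $\alpha=2$ the magnetization jumps at the transition \cite{ACCN}; see \cite{Bha} for the size of the jump. For $1<\alpha<2$ the transition is continuous \cite{ADS}, and contour methods do not reach it.

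The renormalization group \cite{FMN,Kos} predicts that the critical spin field has scaling dimension
\[
\Delta=1-\alpha/2,
\]
and that it is Gaussian precisely when $\alpha\leq3/2$. The value of $\Delta$ follows from classical inequalities. For $\alpha<3/2$ the exponents are those of mean-field theory \cite{AF}, and Panis \cite{Pan} proved that the scaling limits are Gaussian up to and including $\alpha=3/2$. On the non-Gaussian side, rigorous renormalization has been carried out for weakly coupled long-range $\phi^4$ models close to the threshold \cite{BMS,Sla,LSW}.

Conformal invariance is a more delicate question, since a long-range model has no local stress tensor. Paulos, Rychkov, van Rees and Zan \cite{PRRZ} derived it to all orders of perturbation theory around the threshold. Abdesselam \cite{Abd} formulated it as a mathematical conjecture for long-range $\phi^4$ fields, and it is the starting point of recent physics work on the chain \cite{BLMV}. For Ising ferromagnets with non-Gaussian limits, the only proofs we know concern the planar model \cite{CHI} and its small finite-range perturbations \cite{OAI}.

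Our main result, Theorem \ref{thm:main}, says that for every $1<\alpha<2$, every even $n$, all distinct $x_1,\dots,x_n\in\R$ and every M\"obius map $f$ which is finite at these points, the critical state satisfies
\begin{equation}\label{ratio}
\lim_{L\to\infty}
\frac{\la\sigma_{\lfloor Lf(x_1)\rfloor}\cdots\sigma_{\lfloor Lf(x_n)\rfloor}\ra}
{\la\sigma_{\lfloor Lx_1\rfloor}\cdots\sigma_{\lfloor Lx_n\rfloor}\ra}
=\prod_{a=1}^n|f'(x_a)|^{-\Delta}.
\end{equation}
Equivalently, every subsequential scaling limit is M\"obius covariant. Scale invariance is part of the conclusion and is not assumed. Our second result, Theorem \ref{thm:nontrivial}, says that no such limit is Gaussian when $\alpha>3/2$. We do not prove that the subsequential limit is unique. In this respect \eqref{ratio} is a statement of the same kind as the rotational invariance of planar models proved in \cite{DKKMO}.

The heuristics is the following. Put $N$ equally spaced spins on a circle, interacting through the chordal distance. Write the partition function as $Z_N=\exp(pN+F_N)$, where $p$ is the pressure of the infinite chain. A M\"obius map turns this system into one with a non-uniform density of sites $N\rho(t)$, where $\int_0^1\rho=1$, and it does not change the partition function. Reflection positivity bounds a non-uniform system by uniform ones, so we expect
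\begin{equation}\label{heur}
F_N\leq\int_0^1F_{N\rho(t)}\,dt+\text{a small error}.
\end{equation}
Thus $F_N$ is almost convex in $N$. If it is also bounded, then \eqref{heur} is almost an equality for large $N$, and so is the Cauchy--Schwarz inequality behind it. Equality there means that the distorted system is symmetric under a reflection which is \emph{not} a symmetry of its sites. This reflection and the isometries of the circle generate the M\"obius group.

The quantity $F_N$ is a lattice counterpart of the boundary entropy of Affleck and Ludwig \cite{AL}. The idea that such an entropy is monotone, and stationary only for conformal theories, is the $g$-theorem of Friedan and Konechny \cite{FK1}. Our guide was its derivation for line defects by Cuomo, Komargodski and Raviv-Moshe \cite{CKR}, who combine M\"obius invariance and reflection positivity at the level of formal Ward identities. These arguments give no lower bound on the entropy, a problem discussed in \cite{FK2}. We replace the Ward identities by a chessboard estimate, which makes sense on the lattice, and we bound $F_N$ on both sides. Reflections and M\"obius maps were also combined, for a different purpose, by Frank and Lieb \cite{FL}.

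The resulting description of the critical chain is summarized below.
\begin{center}
\begin{tabular}{c|c|c}
 & $1<\alpha\leq3/2$ & $3/2<\alpha<2$\\ \hline
M\"obius covariant & yes (Theorem \ref{thm:main}) & yes (Theorem \ref{thm:main})\\
Gaussian & yes \cite{Pan} & no (Theorem \ref{thm:nontrivial})
\end{tabular}
\end{center}

Section 2 fixes the notation and collects correlation inequalities. Section 3 introduces Ising models on tilings and bounds their entropy. Conformal invariance is proved in Section 4, and non-Gaussianity in Section 5.

\section{Definitions and notations}

\subsection{The model}

A \emph{ferromagnet} on a finite set $V$ is a symmetric matrix $J$ with nonnegative entries and zero diagonal. Its partition function is
\[
Z=\sum_{\sigma\in\{-1,+1\}^V}\exp\Big(\frac\beta2\sum_{x,y\in V}J_{xy}\sigma_x\sigma_y\Big),
\]
and its Gibbs state is obtained by normalizing the summands. We write $\sigma_A=\prod_{x\in A}\sigma_x$. For a finite $\Lambda\subset\Z$ with $J_{xy}=|x-y|^{-\alpha}$, the state is denoted by $\la\cdot\ra_\Lambda$ and the partition function by $Z_\Lambda$.

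Throughout, $1<\alpha<2$ is fixed and $\beta=\beta_c\in(0,\infty)$ is the threshold for spontaneous magnetization. Let $\la\cdot\ra$ be the limit of $\la\cdot\ra_\Lambda$ as $\Lambda\nearrow\Z$. It is the only Gibbs measure at $\beta_c$ \cite{ADS}. Set
\[
p=\lim_{n\to\infty}\frac1n\log Z_{[1,n]},\qquad G(x)=\la\sigma_0\sigma_x\ra,\qquad s=\alpha-1=1-2\Delta,\qquad B(x)=(1+|x|)^{-2\Delta}.
\]
The letters $c,C$ denote positive constants which may change from line to line. They never depend on the scales $L$ and $N$.

Let $\R^n_{\neq}$ be the set of $n$-tuples of distinct real numbers. For $n$ even and $L\geq1$ define
\[
S^L_n(x_1,\dots,x_n)=L^{n\Delta}\la\sigma_{\lfloor Lx_1\rfloor}\cdots\sigma_{\lfloor Lx_n\rfloor}\ra .
\]
The odd correlations vanish.

\begin{definition}
A \emph{scaling limit} is a family $(S_n)_{n\text{ even}}$ such that, along some sequence $L\to\infty$, each $S_n^L$ converges to $S_n$ locally uniformly on $\R^n_{\neq}$.
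\end{definition}

The \emph{M\"obius maps} of the line are $f(x)=(ax+b)/(cx+d)$, with real coefficients and $ad\neq bc$. For a function $S$ of $n$ variables and a change of variable $f$, we put
\[
f^*S(x_1,\dots,x_n)=\prod_{a=1}^n|f'(x_a)|^{\Delta}\;S(f(x_1),\dots,f(x_n)).
\]

\subsection{Correlation inequalities}

We use the following classical facts.
\begin{itemize}
\item \emph{Griffiths' inequalities.} In a ferromagnet, $\la\sigma_A\sigma_{A'}\ra\geq\la\sigma_A\ra\la\sigma_{A'}\ra$ and $\la\sigma_A\ra\geq0$. In particular $Z$ and $\la\sigma_A\ra$ increase with the couplings.
\item \emph{The Gaussian inequality} \cite{New1}. In a ferromagnet, $\la\sigma_{x_1}\cdots\sigma_{x_n}\ra$ is at most the sum, over all pairings of the indices, of the products of two-point functions.
\item \emph{Monotonicity} \cite{MMS,Heg}. The function $G(x)$ is nonincreasing in $|x|$.
\item \emph{The infrared bound} \cite{FILS,AF}. For $\beta'<\beta_c$, the Fourier transform of the two-point function at $\beta'$ is at most $C|k|^{-s}/\beta'$ for $0<|k|\leq\pi$.
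\item \emph{The Simon--Lieb criterion} \cite{Sim,Lie,DT}. At $\beta_c$, every finite $\Lambda\ni0$ satisfies
\begin{equation}\label{SL}
\beta\sum_{u\in\Lambda,\,v\notin\Lambda}\la\sigma_0\sigma_u\ra_\Lambda\,|u-v|^{-\alpha}\geq1 .
\end{equation}
\end{itemize}
The three lemmas of this section are proved by standard arguments.

\begin{lemma}\label{lem:two}
We have $cB\leq G\leq CB$. Moreover $\sum_{x,y\in[1,L]}\la\sigma_x\sigma_y\ra_{[1,L]}\geq cL^{\alpha}$ for every integer $L\geq1$.
\end{lemma}
\begin{proof}
Integrate the infrared bound against the Fej\'er kernel and let $\beta'\uparrow\beta_c$. Correlations with free boundary condition are left-continuous, so $\sum_{|x|\leq n}G(x)\leq Cn^s$. Monotonicity gives $G\leq CB$.

Apply \eqref{SL} to $\Lambda=[-\ell,\ell]$ with $0\leq\ell\leq n$. This gives
\[
c\leq\sum_{|u|\leq\ell}\la\sigma_0\sigma_u\ra_{[-n,n]}(\ell+1-|u|)^{-s}.
\]
Since $s<1$, averaging over $\ell$ yields $\sum_{|u|\leq n}\la\sigma_0\sigma_u\ra_{[-n,n]}\geq cn^s$, which implies the last claim. It also implies $cn^s\leq Cm^s+2nG(m)$ for $1\leq m\leq n$. Taking for $n$ a large fixed multiple of $m$, we obtain $G\geq cB$.
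\end{proof}

The next inequality is a variant of the one of Simon and Lieb.

\begin{lemma}\label{lem:comp}
Let $J^0\leq J^1$ be ferromagnets on $V$, and let $A\subset V$ have even cardinality. Then
\[
0\leq\la\sigma_A\ra_1-\la\sigma_A\ra_0\leq\beta\sum_{a\in A}\sum_{u,v\in V}\la\sigma_a\sigma_u\ra_0\,(J^1-J^0)_{uv}\,\la\sigma_{A\setminus\{a\}}\sigma_v\ra_1 .
\]
Furthermore, the matrices of two-point functions satisfy, entry by entry,
\begin{equation}\label{comp2}
G^1\leq G^0+\beta\,G^0(J^1-J^0)G^1 .
\end{equation}
\end{lemma}
\begin{proof}
Represent $J^1$ by \emph{old} edges with couplings $J^0$ and parallel \emph{new} edges with couplings $J^1-J^0$. We use random currents, with weights $\prod_e(\beta J_e)^{\mathbf n_e}/\mathbf n_e!$. Consider pairs $(\mathbf n,\mathbf n')$, where $\mathbf n$ lives on all edges and $\mathbf n'$ on the old ones. By a cluster we mean a connected component of the graph of old edges on which $\mathbf n+\mathbf n'>0$. The switching lemma \cite{GHS,ADS} states that the total weight of the pairs with sources $(X\triangle Y,Y)$ equals the total weight of those pairs with sources $(X,\emptyset)$ for which every cluster contains an even number of points of $Y$.

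Hence $Z_0Z_1(\la\sigma_A\ra_1-\la\sigma_A\ra_0)$ is the weight of the pairs with sources $(A,\emptyset)$ for which the cluster of some $a\in A$ contains an odd number of points of $A$. By parity, some new edge $uv$ with $\mathbf n_{uv}\geq1$ has its endpoint $u$ in that cluster. Lower $\mathbf n_{uv}$ by one. The original weight is at most $\beta(J^1-J^0)_{uv}$ times the new one, the sources of $\mathbf n$ become $A\triangle\{u,v\}$, and $a,u$ still lie in one cluster. Switching $Y=\{a\}\triangle\{u\}$ gives the first claim. When $|A|=2$, both points of $A$ lie in odd clusters. We may then fix $a$, which gives \eqref{comp2}.
\end{proof}

\begin{lemma}\label{lem:compact}
Every sequence $L\to\infty$ has a subsequence which defines a scaling limit. Every scaling limit is continuous and strictly positive on $\R^n_{\neq}$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:two} and the inequalities above, $S_n^L$ is locally bounded above and below on $\R^n_{\neq}$, uniformly in $L$. The kernel
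\begin{equation}\label{linekernel}
(x+y)^{-\alpha}=\frac1{\Gamma(\alpha)}\int_0^\infty e^{-\lambda x}e^{-\lambda y}\lambda^{\alpha-1}\,d\lambda,\qquad x,y>0,
\end{equation}
is positive semidefinite. The state is therefore reflection positive through both sites and bonds, and it has a transfer operator $0\leq T\leq1$ \cite{FILS}.

Let $y_1<\dots<y_n$ be integers whose gaps are at least $\varepsilon L$. Put $m=y_{a+1}-y_a$ and $\ell=\lfloor m/3\rfloor$. Then $\la\sigma_{y_1}\cdots\sigma_{y_n}\ra=(\Psi,T^{m-2\ell}\Psi')$, where $\|\Psi\|^2$ and $\|\Psi'\|^2$ are correlations of $2a$ and $2(n-a)$ spins at mutual distances at least $2\lfloor\varepsilon L/3\rfloor$. The Gaussian inequality gives $\|\Psi\|\|\Psi'\|\leq C_\varepsilon L^{-n\Delta}$. Since $\|T^q(1-T)\|\leq1/q$, increasing one gap by one changes the correlation by at most $C_\varepsilon L^{-n\Delta-1}$. Translation invariance and the Arzel\`a--Ascoli theorem finish the proof.
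\end{proof}

\section{Tilings}

A M\"obius map does not preserve the lattice, so we need a class of Ising models which is stable, at least approximately, under these maps and under reflections. Let $\T=\R/\Z$ and
\[
K(t)=\Big|\frac{\sin\pi t}{\pi}\Big|^{-\alpha}.
\]
The M\"obius maps of $\T$ are the conjugates of those of the line by $t\mapsto\tan\pi t$. If $f$ is one of them and $x(t)=-\cot\pi t$, then
\begin{equation}\label{mobius}
|f'(t)f'(t')|^{\alpha/2}K(f(t)-f(t'))=K(t-t')=\frac{|x'(t)x'(t')|^{\alpha/2}}{|x(t)-x(t')|^{\alpha}} .
\end{equation}

\begin{definition}
A \emph{tiling} $\cT$ of $\T$, or of an arc of $\T$, is a partition into finitely many arcs. If these have midpoints $t_i$ and lengths $w_i$, the associated ferromagnet and \emph{spin field} are
\[
J_{ij}=(w_iw_j)^{\alpha/2}K(t_i-t_j)\quad(i\neq j),\qquad \varphi(h)=\sum_iw_i^{\alpha/2}h(t_i)\sigma_i .
\]
We write $Z(\cT)$ and $\la\cdot\ra_\cT$ for the partition function and the state. If there are $N$ tiles, the \emph{entropy} of $\cT$ is $F(\cT)=\log Z(\cT)-pN$.
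\end{definition}

Tilings of an interval of $\R$ are treated in the same way, with $|t|^{-\alpha}$ in place of $K(t)$. Note that equal tiles on the line have couplings $|i-j|^{-\alpha}$, whatever their length.

The \emph{uniform tiling} of $\T$ consists of the arcs $[i/N,(i+1)/N)$, $i\in\Z/N\Z$. Its couplings, partition function, state, two-point function and entropy are denoted by $J^N$, $Z_N$, $\la\cdot\ra_N$, $G_N$ and $F_N$. On $\Z/N\Z$, $|i|$ is the distance to $0$. We have
\begin{equation}\label{JN}
0\leq J^N_{ij}-|i-j|^{-\alpha}\leq CN^{-\alpha},\qquad i\neq j.
\end{equation}

\subsection{Reflection positivity}

The classical integral
\begin{equation}\label{laplace}
K(t)=\frac{(2\pi)^{\alpha-1}}{\Gamma(\alpha)}\int_\R e^{\pi\omega(1-2t)}\,\big|\Gamma(\tfrac\alpha2+i\omega)\big|^2\,d\omega,\qquad0<t<1,
\end{equation}
provides vectors $v_t$, $0<t<1/2$, in a real Hilbert space such that $(v_t,v_{t'})=\beta K(t+t')$. In the symmetric Fock space over it, the exponential vectors satisfy $(\mathcal E(v),\mathcal E(v'))=e^{(v,v')}$. To a tiling $\mathcal A$ of $[0,1/2]$ we attach the vector
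\[
\Psi(\mathcal A)=\sum_\sigma\exp\Big(\frac\beta2\sum_{i,j}J_{ij}\sigma_i\sigma_j\Big)\,\mathcal E\Big(\sum_iw_i^{\alpha/2}\sigma_iv_{t_i}\Big).
\]
With $\theta(t)=-t$, any two such tilings satisfy
\begin{equation}\label{RP}
Z(\mathcal A\cup\theta\mathcal B)=(\Psi(\mathcal A),\Psi(\mathcal B))\leq Z(\mathcal A\cup\theta\mathcal A)^{1/2}\,Z(\mathcal B\cup\theta\mathcal B)^{1/2}.
\end{equation}
By rotation invariance, the same inequality holds for the reflection in any diameter.

Let $k$ be even and suppose that all the points $j/k$ are endpoints of tiles of $\cT$. Denote by $\cT^{(j)}$ the tiling of $\T$ obtained from the part of $\cT$ in the sector $[(j-1)/k,j/k]$ by successive reflections in the ends of the sectors. The chessboard estimate of \cite{FILS} takes the following form.

\begin{lemma}\label{lem:chess}
$\log Z(\cT)\leq\frac1k\sum_{j=1}^k\log Z(\cT^{(j)})$.
\end{lemma}
\begin{proof}
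Consider the finitely many tilings which agree, on each sector, with one of the $\cT^{(j)}$. Among them, maximize the difference between the two sides of the claimed inequality. By \eqref{RP}, reflecting either half of a maximizer in a diameter through a point $j/k$ gives another maximizer. Such a reflection can be used to double a run of sectors that agree with a given $\cT^{(j)}$, until the run fills the circle. Hence some $\cT^{(j)}$ is a maximizer, and for it the difference is zero.
\end{proof}

On the line, reflection positivity gives an exact bound. It will be important to allow a shift of the spins. Put $\widehat J=\sum_{x\neq0}|x|^{-\alpha}$ and, for $b\in\R$,
\begin{align}
Z(\cT;b)&=\sum_\sigma\exp\Big(\frac\beta2\sum_{i,j}J_{ij}(\sigma_i-b)(\sigma_j-b)+\beta\widehat J\sum_i\big(b\sigma_i-\tfrac{b^2}2\big)\Big)\label{shift1}\\
&=\sum_\sigma\exp\Big(\frac\beta2\sum_{i,j}J_{ij}\sigma_i\sigma_j+\beta\sum_i\mu_i\big(b\sigma_i-\tfrac{b^2}2\big)\Big),\qquad \mu_i=\widehat J-\sum_jJ_{ij}.\label{shift2}
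\end{align}

\begin{lemma}\label{lem:line}
If $\cT$ is a tiling of an interval of $\R$ with $N$ tiles, then $Z(\cT;b)\leq e^{pN}$ for every $b$.
\end{lemma}
\begin{proof}
Encode a tiling by the word $X$ of its lengths, and let $\overline X$ be the reversed word. The empty word has partition function $1$. By \eqref{linekernel} and \eqref{shift1}, $Z(\overline XY;b)$ is a positive semidefinite kernel in $X,Y$. Given a word $X$ and a length $w$, the Cauchy--Schwarz inequality for $w^{n-1}X$ and $w^{n+1}X$ shows that
\[
z_n=Z(\overline Xw^{2n}X;b),\qquad n\geq0,
\]
is log-convex. In \eqref{shift2}, the tiles of $X$ and $\overline X$ contribute a bounded energy, and $\sum_i|\mu_i|=o(n)$. Thus $z_n^{1/n}\to e^{2p}$, and log-convexity gives $z_1\leq e^{2p}z_0$. By induction on the number $N$ of letters of $X$, we get $Z(\overline XX;b)\leq e^{2pN}$. Finally $Z(X;b)^2\leq Z(\overline XX;b)$.
\end{proof}

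\subsection{Entropy bounds}

The next proposition contains the a priori estimates on the circle. The comparison with covering graphs in its proof is a special case of a theorem of Ruozzi \cite{Ruo}.

\begin{proposition}\label{prop:bounded}
For all $N$, we have $|F_N|\leq C$ and $G_N(i,j)\leq CB(i-j)$.
\end{proposition}
\begin{proof}
We may assume that $N$ is large.

\emph{Lower bound on $F_N$.} Consider the truncated couplings $|i-j|^{-\alpha}\mathbf 1_{\{|i-j|<N/2\}}$. Let $\tilde p$ be their pressure and $\tilde Z_M$ their partition function on $\Z/M\Z$, $M\geq N$. The model on $\Z/2M\Z$ is a double cover of the one on $\Z/M\Z$. Write the two spins above a site $i$ as $\xi_i+\eta_i$ and $\xi_i-\eta_i$. The two lifts of an edge $ij$ contribute $2\beta J_{ij}(\xi_i\xi_j\pm\eta_i\eta_j)$ to the exponent. For two disjoint copies all the signs would be $+$. Given $\xi$, the nonzero $\eta_i$ are Ising spins, and expanding the exponential shows that their partition function is largest when all the signs are $+$. Hence $\tilde Z_{2M}\leq\tilde Z_M^2$, and by iteration $\log\tilde Z_N\geq N\tilde p$.

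By \eqref{JN}, $Z_N\geq\tilde Z_N$. By convexity of the pressure in the couplings, Griffiths' inequalities and Lemma \ref{lem:two},
\[
p-\tilde p\leq\beta\sum_{x\geq N/2}x^{-\alpha}G(x)\leq C/N .
\]
Therefore $F_N\geq-C$.

\emph{Upper bound on $F_N$.} Let $x_i=x((i-\frac12)/N)$ and $w_i=x'((i-\frac12)/N)/N$ for $1\leq i\leq N$, where $x(t)=-\cot\pi t$. By \eqref{mobius}, $J^N_{ij}=(w_iw_j)^{\alpha/2}|x_i-x_j|^{-\alpha}$. Put $d_i=\min\{i,N+1-i\}$. The function $x'$ is convex and $x'''(t)\leq Cx'(t)/\min\{t,1-t\}^2$, so the trapezoidal rule gives
\[
1\leq\frac{(w_i+w_{i+1})/2}{x_{i+1}-x_i}\leq1+Cd_i^{-2}.
\]
Let $J$ be the ferromagnet of the tiling of an interval by tiles of lengths $w_1,\dots,w_N$. The last display implies $|J_{ij}-J^N_{ij}|\leq C(d_i^{-2}+d_j^{-2})J^N_{ij}$, whence $\sum_{i,j}|J_{ij}-J^N_{ij}|\leq C$. By \eqref{shift1} and Lemma \ref{lem:line}, the shifted partition function of the uniform tiling is at most $Ce^{pN}$ for $|b|\leq1$. In view of \eqref{shift2}, this reads
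\begin{equation}\label{shifted}
e^{F_N}\Big\la\exp\Big(\beta\mu\sum_i\big(b\sigma_i-\tfrac{b^2}2\big)\Big)\Big\ra_N\leq C,\qquad\mu=\widehat J-\sum_jJ^N_{0j}.
\end{equation}
The choice $b=0$ gives $F_N\leq C$.

\emph{The susceptibility.} A Riemann sum shows that
\[
\lim_{N\to\infty}N^s\mu=\frac{2^\alpha}{\alpha-1}-2\int_0^{1/2}\big(K(t)-t^{-\alpha}\big)dt=-\pi^{\alpha-1/2}\,\frac{\Gamma(\frac{1-\alpha}2)}{\Gamma(1-\frac\alpha2)}>0 .
\]
For the second equality, note that both sides are meromorphic in $\operatorname{Re}\alpha<3$ and equal $-\int_0^1K$ when $\alpha<1$. Take $b=N^{-\Delta}$ in \eqref{shifted}. Then $N\mu b^2\leq C$ and $\mu b\geq cN^{-\alpha/2}$. Using $F_N\geq-C$ and spin-flip symmetry, we find $\la\cosh(cN^{-\alpha/2}\sum_i\sigma_i)\ra_N\leq C$. By rotation invariance,
\begin{equation}\label{susc}
\sum_jG_N(i,j)\leq CN^s .
\end{equation}

\emph{The pointwise bound.} For an integer $\ell\in[N/8,N/4]$, apply \eqref{comp2} with $J^1=J^N$, and with $J^0_{uv}=|u-v|^{-\alpha}$ inside $[-\ell,\ell]$ and zero elsewhere. We obtain
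\[
G_N(0,j)\leq G(|j|)+\beta\sum_vr_\ell(v)\,G_N(v,j),\qquad r_\ell(v)=\sum_{|u|\leq\ell}G(u)\,(J^N-J^0)_{uv}.
\]
Separating $|u|\leq\ell/2$ from $|u|>\ell/2$ and using \eqref{JN}, we get
\[
r_\ell(v)\leq CN^{-1}+CN^{-2\Delta}(|v|-\ell)^{-s}\,\mathbf 1_{\{|v|>\ell\}} .
\]
The average of the right-hand side over $\ell$ is at most $C/N$. Hence \eqref{susc} gives $G_N(0,j)\leq G(|j|)+CN^{-2\Delta}\leq CB(j)$.
\end{proof}

The tilings produced by reflections are not uniform, so we need these bounds to be stable. Let $\kappa\in(0,1/2)$ be a small constant, depending only on $\alpha$, which is fixed in the next proof.

\begin{definition}
Let $0<\delta\leq1$. A tiling of $\T$ with $N\geq2$ tiles, numbered cyclically, is \emph{$\delta$-regular} if $|Nw_i-Nw_j|\leq\kappa\min\{|i-j|/N,\delta\}$ for all $i,j$.
\end{definition}

\begin{proposition}\label{prop:regular}
A $\delta$-regular tiling $\cT$ with $N$ tiles satisfies
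\[
\la\sigma_i\sigma_j\ra_\cT\leq CB(i-j)\qquad\text{and}\qquad|F(\cT)-F_N|\leq C\delta^{\Delta}\log N .
\]
\end{proposition}
\begin{proof}
Put $a_i=Nw_i$. These numbers have mean one, so $|a_i-1|\leq\kappa\delta$. Fix $1\leq n\leq N/2$, and set $u=n/N$ and $m=\min\{u,\delta\}$. For any sequence $y$ write
\[
\overline y_i=\frac1n\Big(\frac{y_i}2+y_{i+1}+\dots+y_{i+n-1}+\frac{y_{i+n}}2\Big).
\]
Then $t_{i+n}-t_i=u\overline a_i$. The function $\phi(t)=\log(|t|^\alpha K(t))$ is smooth on $(-1,1)$, and
\[
\varepsilon_i\coloneqq\log\frac{J_{i,i+n}}{J^N_{i,i+n}}=\frac\alpha2(\log a_i+\log a_{i+n})-\alpha\log\overline a_i+\phi(u\overline a_i)-\phi(u).
\]
Regularity gives $|\varepsilon_i|\leq C\kappa m$. On summing over $i$ the first-order terms cancel. Indeed, $\sum_i\log a_i=\sum_i(\overline{\log a})_i$ and $|(\overline{\log a})_i-\log\overline a_i|\leq Cm^2$, while $\sum_i(\overline a_i-1)=0$ and $u|\overline a_i-1|\leq m$. Consequently
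\begin{equation}\label{firstorder}
|(J-J^N)_{i,i+n}|\leq C\kappa\,m\,n^{-\alpha},\qquad\Big|\sum_i(J-J^N)_{i,i+n}\Big|\leq CNm^2n^{-\alpha}.
\end{equation}

Since $m\leq\delta^\Delta u^{1-\Delta}$, we have $|J-J^N|\leq W$, where
\[
W_{ij}=C\kappa\,\delta^\Delta N^{\Delta-1}|i-j|^{\Delta-1}\quad(i\neq j),\qquad W_{ii}=0 .
\]
For $0<\lambda<1$, separating $|j|\geq|i|/2$ from $|j|<|i|/2$ gives $\sum_j(1+|i-j|)^{-\lambda}B(j)\leq C_\lambda N^{1-\lambda}B(i)$. Regard $B$ as the matrix $B(i-j)$ and use this twice, with $\lambda=1-\Delta$ and $\lambda=2\Delta$. The result is
\begin{equation}\label{BWB}
BWB\leq C\kappa\,\delta^\Delta B .
\end{equation}
Let $G^+$ be the two-point function of $J^N+W$, and let $M=\max_{i,j}G^+_{ij}/B_{ij}$. By \eqref{comp2}, \eqref{BWB} and Proposition \ref{prop:bounded}, $M\leq C+C\kappa M$. We fix $\kappa$ so that $C\kappa\leq1/2$ here. Then $G^+\leq CB$, and Griffiths' inequalities give the first claim.

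If $G'$ is the two-point function of any ferromagnet $J'$ with $|J'-J^N|\leq W$, then \eqref{comp2} gives $0\leq G^+-G'\leq2\beta G^+WG^+\leq C\delta^\Delta B$. In particular, the two-point function $G^\tau$ of $J^N+\tau(J-J^N)$ satisfies $|G^\tau-G_N|\leq C\delta^\Delta B$ for $0\leq\tau\leq1$. Now
\[
F(\cT)-F_N=\frac\beta2\int_0^1\sum_{i,j}(J-J^N)_{ij}\,G^\tau_{ij}\,d\tau .
\]
Recall that $\alpha+2\Delta=2$. By the first bound in \eqref{firstorder}, replacing $G^\tau$ by $G_N$ costs at most
\[
C\delta^\Delta N\sum_{n\leq N/2}n^{-2}\,\frac nN\leq C\delta^\Delta\log N .
\]
As $G_N$ is rotation invariant, the second bound in \eqref{firstorder} shows that what remains is at most $CN\sum_nn^{-2}\min\{n/N,\delta\}^2\leq C\delta$ in absolute value.
\end{proof}

\section{Conformal Invariance}

This section is devoted to our main result.

\begin{theorem}\label{thm:main}
Let $1<\alpha<2$ and $\beta=\beta_c$. For every scaling limit $(S_n)$, every even $n$ and every M\"obius map $f$,
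\[
S_n(x_1,\dots,x_n)=\prod_{a=1}^n|f'(x_a)|^\Delta\;S_n(f(x_1),\dots,f(x_n))
\]
whenever the $x_a$ are distinct and $f$ is finite at each of them. Consequently \eqref{ratio} holds.
\end{theorem}

One distortion of the circle will be enough. Fix an orientation-preserving M\"obius map $f_0$ of $\T$ with
\begin{equation}\label{f0}
f_0(0)=0,\qquad f_0(1/2)\neq1/2,\qquad\|f_0''\|_\infty<\kappa/4 .
\end{equation}
For large $N$ let $k=2\lceil N^{s/4}\rceil$. We correct $f_0$ slightly, so that Lemma \ref{lem:chess} can be applied with $k$ sectors. The points $y_j=f_0^{-1}(j/k)$ are at mutual distances at least $c/k$. Let $y_j'$ be a point of $N^{-1}\Z$ nearest to $y_j$. Adding bump functions to the identity, we find a diffeomorphism $\psi$ of $\T$ with
\[
\psi(y_j')=y_j\quad\text{for all }j,\qquad\|(\psi-\mathrm{id})^{(r)}\|_\infty\leq Ck^r/N\quad\text{for }0\leq r\leq3 .
\]
Then $g=f_0\circ\psi$ tends to $f_0$ in $C^3$ as $N\to\infty$. Let $\cT_N$ be the image of the uniform tiling under $g$. All the points $j/k$ are endpoints of its tiles.

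\begin{lemma}\label{lem:distort}
The couplings $J$ of $\cT_N$ satisfy $\sum_{i,j}|J_{ij}-J^N_{ij}|\leq CN^{-s/2}$.
\end{lemma}
\begin{proof}
Let $\tau_i$ be the midpoints of the uniform tiling. By Taylor's formula, $Nw_i=g'(\tau_i)(1+O(N^{-2}))$ and $t_i=g(\tau_i)+e(\tau_i)$, where $e$ is a periodic function with $\|e'\|_\infty\leq CN^{-2}$. Thus
\[
J_{ij}=\big(1+O(N^{-2})\big)N^{-\alpha}\big(g'(\tau_i)g'(\tau_j)\big)^{\alpha/2}K\big(g(\tau_i)-g(\tau_j)\big).
\]
By \eqref{mobius}, we may replace $g$ by $\psi$ in this formula. The bounds on $\psi'$ and $\psi''$ then give $J_{ij}/J^N_{ij}=1+O(k^2N^{-2}|i-j|)$. Summing, we obtain $Ck^2N^{-2}N^{3-\alpha}=Ck^2N^{-s}\leq CN^{-s/2}$.
\end{proof}

Write $\cT_N=\mathcal A_+\cup\theta\mathcal A_-$, where $\mathcal A_\pm$ are tilings of $[0,1/2]$, and put $\cT_N^\pm=\mathcal A_\pm\cup\theta\mathcal A_\pm$. Define the unit vectors $\Psi_\pm=\Psi(\mathcal A_\pm)/\|\Psi(\mathcal A_\pm)\|$ and the \emph{defect}
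\begin{equation}\label{defect}
D_N=-\log(\Psi_+,\Psi_-)=\tfrac12\log Z(\cT^+_N)+\tfrac12\log Z(\cT_N^-)-\log Z(\cT_N)\geq0 .
\end{equation}
By \eqref{f0}, the two halves contain different fractions of the spins. The next proposition, which is the rigorous form of \eqref{heur}, shows that their vectors nevertheless become parallel.

\begin{proposition}\label{prop:defect}
For $m_0$ large enough, $\displaystyle\sum_{m\geq m_0}\ \min_{2^m\leq N<2^{m+1}}D_N<\infty$.
\end{proposition}
\begin{proof}
Let $N_j$ be the number of tiles of $\cT_N^{(j)}$, that is, $k$ times the number of tiles of $\cT_N$ in the $j$-th sector. Then
\begin{equation}\label{mean}
\frac1k\sum_{j=1}^kN_j=N,\qquad\frac{N_j}N=(f_0^{-1})'(j/k)+o(1)\quad\text{uniformly in }j .
\end{equation}
For large $N$ we have $\|g''\|_\infty\leq\kappa/4$, so the tiles of $\cT_N$ satisfy $|Nw_i-1|\leq\kappa/4$ and $|w_{i+1}-w_i|\leq\kappa/(4N^2)$. Reflections preserve both properties, and the reflected tilings have between $N/2$ and $2N$ tiles. It follows that $\cT_N^\pm$ are $1$-regular. Each $\cT_N^{(j)}$ is $(1/k)$-regular, since it only uses the $N_j/k$ consecutive lengths of one sector.

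Apply Lemma \ref{lem:chess} to $\cT_N^+$ and to $\cT_N^-$, and take the average. By \eqref{defect} and the first identity in \eqref{mean},
\[
F(\cT_N)+D_N\leq\frac1k\sum_{j=1}^kF(\cT_N^{(j)}).
\]
We use Lemma \ref{lem:distort} on the left and Proposition \ref{prop:regular} on the right. With $\gamma=s\Delta/5$, this gives
\begin{equation}\label{convex}
F_N+D_N\leq\frac1k\sum_{j=1}^kF_{N_j}+CN^{-\gamma}.
\end{equation}
The function $(f_0^{-1})'$ has mean one and is not constant. By \eqref{mean} and Jensen's inequality, $\frac1k\sum_j(N_j/N)^{-\gamma}$ converges to a number larger than $1$. The error in \eqref{convex} can therefore be absorbed: for large constants $A$ and $N_0$, the sequence $\widetilde F_N=F_N+AN^{-\gamma}$ satisfies
\begin{equation}\label{submart}
\widetilde F_N+D_N\leq\frac1k\sum_{j=1}^k\widetilde F_{N_j},\qquad N\geq N_0 .
\end{equation}
It is bounded by Proposition \ref{prop:bounded}.

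Let $(X_r)$ be the Markov chain which jumps from $N$ to $N_j$, with $j$ uniform, and is stopped at the first time $\tau$ at which it is smaller than $N_0$. It is a nonnegative integer-valued martingale, hence eventually constant. From any $N\geq N_0$ it moves with positive probability, so $\tau<\infty$ almost surely. By \eqref{submart},
\[
\mathbb E\sum_{r<\tau}D_{X_r}\leq2\sup_N|\widetilde F_N|,
\]
whatever the starting point. Since $X_{r+1}\geq X_r/2$, the chain visits every window $[2^m,2^{m+1})$ with $N_0\leq2^m\leq X_0$ before time $\tau$. Letting $X_0\to\infty$ proves the claim.
\end{proof}

We now turn a small defect into a symmetry. Fix an even $n$ and define, on $\T^n$,
\[
Q_N(t_1,\dots,t_n)=N^{n\Delta}\la\sigma_{\lfloor Nt_1\rfloor}\cdots\sigma_{\lfloor Nt_n\rfloor}\ra_N .
\]
By Proposition \ref{prop:bounded} and the Gaussian inequality, $Q_N$ is at most $C$ times a sum over pairings of products of factors $\operatorname{dist}(t_a,t_b)^{-2\Delta}$. This majorant is integrable, because $2\Delta<1$. Hence $(Q_N)$ is weakly precompact in $L^1(\T^n)$.

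\begin{proposition}\label{prop:circle}
Suppose that $D_N\to0$ and $Q_N\to Q$ weakly along a sequence $N\to\infty$. Then $f^*Q=Q$ almost everywhere, for every M\"obius map $f$ of $\T$.
\end{proposition}
\begin{proof}
For $0<t<1/2$, let $h_t(x)=\beta K(x+t)$ on $[0,1/2]$, and $h_t=0$ on the other half of the circle. These functions span a dense subspace of $C([0,1/2])$. Indeed, suppose that a finite signed measure $\nu$ annihilates all of them. By \eqref{laplace} and uniqueness of the two-sided Laplace transform, $\int e^{-2\pi\omega x}d\nu(x)=0$ for all $\omega$, so $\nu=0$.

Let $a_t$ be the annihilation operator of $v_t$. It satisfies
\[
a_t\,\mathcal E(v)=(v_t,v)\,\mathcal E(v),\qquad[a_t,a^*_{t'}]=\beta K(t+t'),
\]
and exponential vectors belong to the domain of every polynomial in these operators and their adjoints. Applying $a_t$ to $\Psi(\mathcal A)$ inserts the factor $\varphi(h_t)$ in the sum over $\sigma$. To a monomial $P=a_{t_1}\cdots a_{t_r}$ we associate $\cO_P=\prod_i\varphi(h_{t_i})$ and $\theta\cO_P=\prod_i\varphi(h_{t_i}\circ\theta)$. For two monomials $P,P'$,
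\begin{equation}\label{insert}
(P\Psi_+,P'\Psi_-)=e^{-D_N}\la\cO_P\,\theta\cO_{P'}\ra_{\cT_N},\qquad(P\Psi_\pm,P'\Psi_\pm)=\la\cO_P\,\theta\cO_{P'}\ra_{\cT_N^\pm}.
\end{equation}

The tilings $\cT_N^\pm$ are $1$-regular. By Proposition \ref{prop:regular} and the Gaussian inequality, the second expression in \eqref{insert} is bounded in $N$ for any fixed $P,P'$. Normal ordering $P^*PP^*P$, we see that $\|P^*P\Psi_\pm\|$ is bounded as well. Since $\|\Psi_+-\Psi_-\|^2\leq2D_N$,
\[
\|P(\Psi_+-\Psi_-)\|^2=\big(\Psi_+-\Psi_-,\,P^*P(\Psi_+-\Psi_-)\big)\leq C_P\sqrt{D_N}\longrightarrow0 .
\]
We may thus exchange $\Psi_+$ and $\Psi_-$ in the first expression in \eqref{insert}, and we obtain
\begin{equation}\label{exchange}
\la\cO_P\,\theta\cO_{P'}\ra_{\cT_N}-\la\cO_{P'}\,\theta\cO_P\ra_{\cT_N}\longrightarrow0 .
\end{equation}

Let us identify the limits. By Lemma \ref{lem:distort}, the density of $\la\cdot\ra_{\cT_N}$ with respect to $\la\cdot\ra_N$ tends uniformly to $1$. For a bounded, piecewise continuous $h$, the spin field of $\cT_N$ can be written as
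\[
\varphi(h)=N^\Delta\int_\T h^{[N]}(t)\,\sigma_{\lfloor Nt\rfloor}\,dt,
\]
where $h^{[N]}$ converges boundedly and almost everywhere to $(f_0')^{1-\Delta}\,h\circ f_0$. Using the integrable majorant of $Q_N$ and changing variables, we get
\[
\Big\la\prod_{a=1}^n\varphi(h^a)\Big\ra_{\cT_N}\longrightarrow\int_{\T^n}\prod_{a=1}^nh^a(y_a)\;(f_0^{-1})^*Q(y)\,dy
\]
for any such functions $h^1,\dots,h^n$. By \eqref{exchange}, this integral does not change when every $h^a$ is replaced by $h^a\circ\theta$, provided that each $h^a$ is of the form $h_t$ or $h_t\circ\theta$. By density, $(f_0^{-1})^*Q$ is invariant under $\theta$. In other words, $Q$ is invariant under $\theta_0=f_0^{-1}\circ\theta\circ f_0$.

The M\"obius maps $f$ with $f^*Q=Q$ form a group. This group contains the isometries of $\T$, by the dihedral symmetry of $Q_N$. It also contains $\theta_0$, which is not an isometry, since its two fixed points are not antipodal by \eqref{f0}. Let the M\"obius group act on the hyperbolic disc, so that the isometries of $\T$ form the stabilizer of the centre. The orbit of the centre under our group contains a point at some distance $r>0$ from it. Hence, together with any of its points, the orbit contains the whole hyperbolic circle of radius $r$ around that point. The orbit is therefore the whole disc, and our group is the whole M\"obius group.
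\end{proof}

It remains to compare a short arc of the circle with the line.

\begin{lemma}\label{lem:local}
Let $n$ be even and let $\mathcal K\subset\R^n_{\neq}$ be compact. If $L$ and $N/L$ are large enough, then
\[
\big|(L/N)^{n\Delta}\,Q_N(Lx/N)-S_n^L(x)\big|\leq C_{\mathcal K}\,(L/N)^{2\Delta},\qquad x\in\mathcal K .
\]
\end{lemma}
\begin{proof}
Let $A=\{\lfloor Lx_1\rfloor,\dots,\lfloor Lx_n\rfloor\}\subset[-N/8,N/8]$ and $\Lambda=[-N/4,N/4]\cap\Z$. We compare both $\la\sigma_A\ra_N$ and $\la\sigma_A\ra$ with $\la\sigma_A\ra_\Lambda$ by means of Lemma \ref{lem:comp}. For the line, we apply the lemma in a finite interval and let the interval grow.

In both cases all two-point functions are at most $CB$. The Gaussian inequality gives
\[
\la\sigma_{A\setminus\{a\}}\sigma_v\ra_1\leq C_{\mathcal K}L^{-(n-2)\Delta}\sum_{a'\in A}B(v-a').
\]
It is thus enough to show that, for $a,a'\in A$,
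\[
\sum_{u\in\Lambda}\sum_vB(a-u)\,(J^1-J^0)_{uv}\,B(v-a')\leq CN^{-2\Delta}.
\]
By \eqref{JN}, the terms with $v\in\Lambda$ contribute at most $CN^{-\alpha}N^{2s}=CN^{-2\Delta}$. For $v\notin\Lambda$ we have $B(v-a')\leq CN^{-2\Delta}$, and the remaining sum is at most $C\sum_{u\in\Lambda}B(a-u)\operatorname{dist}(u,\Lambda^c)^{-s}\leq C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $S_n^L\to S_n$ along a sequence $L\to\infty$, and let $R$ be large. Each interval $[RL,4RL]$ contains a dyadic window. By Proposition \ref{prop:defect}, we can choose $N\in[RL,4RL]$ so that $D_N\to0$. Passing to a subsequence, we may assume that $N/L\to\rho\in[R,4R]$ and that $Q_N\to Q$ weakly.

Let $\tau_\rho(x)=\pi^{-1}\arctan(\pi x/\rho)$, which conjugates the M\"obius maps of the line to those of the circle. By Proposition \ref{prop:circle}, the function $S^{(R)}=\tau_\rho^*Q$ satisfies $f^*S^{(R)}=S^{(R)}$ almost everywhere, for every M\"obius map $f$ of the line.

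On the other hand, Lemma \ref{lem:local} passes to the weak limit. On each compact $\mathcal K\subset\R^n_{\neq}$, and for $R$ large, it gives
\[
|\rho^{-n\Delta}Q(x/\rho)-S_n(x)|\leq C_{\mathcal K}R^{-2\Delta}\quad\text{almost everywhere}.
\]
As $R\to\infty$, the maps $\rho\tau_\rho$ converge to the identity in $C^1$ on compact sets. Since $S_n$ is continuous, $S^{(R)}\to S_n$ in $L^\infty_{\mathrm{loc}}(\R^n_{\neq})$. Hence $f^*S_n=S_n$ almost everywhere, and by continuity at every point where both sides are defined.

Finally, by Lemma \ref{lem:compact}, every sequence $L\to\infty$ has a subsequence with a strictly positive scaling limit. Along that subsequence the ratio in \eqref{ratio} tends to $\prod_a|f'(x_a)|^{-\Delta}$. This proves \eqref{ratio}.
\end{proof}

\section{Non-Gaussian Limits}

For a Gaussian field, Theorem \ref{thm:main} only says that the two-point function is a pure power. We now show that the field is not Gaussian when $\alpha>3/2$. The idea is that a small fourth cumulant must grow from one scale to the next. An instability argument in a similar spirit was used by Hutchcroft \cite{Hut} for long-range percolation.

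\begin{theorem}\label{thm:nontrivial}
Let $3/2<\alpha<2$ and $\beta=\beta_c$. There is $c>0$ such that every scaling limit satisfies
\[
\int_{[0,1]^4}\big(S_4(x_1,x_2,x_3,x_4)-3\,S_2(x_1,x_2)\,S_2(x_3,x_4)\big)\,dx\leq-c .
\]
In particular, Wick's rule fails for every scaling limit.
\end{theorem}

Let $u_4$ and $u_6$ be the joint cumulants of four and six spins, not necessarily distinct, in a ferromagnet. Let $\kappa_4$ and $\kappa_6$ be the cumulants of the total magnetization. We need three facts.
\begin{itemize}
\item We have $u_4\leq0\leq u_6$, by Shlosman's theorem \cite{Shl}.
\item The function $|u_4|$ increases with each coupling, by the theorem of Camia, Jiang and Newman \cite{CJN}.
\item We have $\kappa_6\leq C|\kappa_4|^{3/2}$ with an absolute constant. Indeed, the Lee--Yang theorem provides numbers $z_j>0$ with $\kappa_4=-12\sum_jz_j^{-4}$ and $\kappa_6=240\sum_jz_j^{-6}$ \cite{New2}.
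\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:nontrivial}]
For an integer $L\geq1$, let $U(L)$ be the value of $|\kappa_4|$ in the state $\la\cdot\ra_{[1,L]}$, and put $\lambda(L)=U(L)/L^{2\alpha}$. The function $U$ is nondecreasing and $U(1)=2$. We claim that $\inf_L\lambda(L)>0$.

Let $q\geq4$ be an integer and let $0<\eta<1$. Divide $[1,qL]$ into blocks $\Lambda_1,\dots,\Lambda_q$ of length $L$. Let $J^0$ consist of the couplings $|x-y|^{-\alpha}$ inside the blocks. Let $W$ consist of those between different blocks with $|x-y|\geq\eta L$. For $0\leq t\leq1$, a superscript $t$ refers to the ferromagnet $J^0+tW$. Put $\chi(x)=\sum_yG^1(x,y)$, so that $\chi\leq C(qL)^s$.

The couplings missing from $J^0+W$ have total mass at most $Cq(\eta L)^{2-\alpha}$. By \eqref{comp2} and Lemma \ref{lem:two},
\begin{equation}\label{chilower}
\sum_x\chi(x)\geq c(qL)^\alpha-Cq(\eta L)^{2-\alpha}(qL)^{2s}\geq\frac c2(qL)^\alpha,
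\end{equation}
once $\eta$ is chosen small in terms of $q$. Here we used that $2-\alpha+2s=\alpha$.

Define the vector $\xi_t=1+\beta(1-t)W\chi$. Then $1\leq\xi_t\leq C_q$, and \eqref{comp2} gives $\chi\leq G^t\xi_t$. Regard the cumulants as multilinear forms and let $V(t)=|u_4^t|(\xi_t,\xi_t,\xi_t,\xi_t)$. Since odd cumulants vanish,
\[
\partial_tu_4^t(x_1,\dots,x_4)=\beta\sum_{y,z}W_{yz}\Big(\frac12u_6^t(x_1,\dots,x_4,y,z)+\sum_{a=1}^4G^t(x_a,y)\,u_4^t\big(z,(x_b)_{b\neq a}\big)\Big).
\]
Therefore
\[
V'(t)=4\beta\,|u_4^t|\big(\xi_t,\xi_t,\xi_t,W(G^t\xi_t-\chi)\big)-\frac\beta2\sum_{y,z}W_{yz}\,u_6^t(\xi_t,\xi_t,\xi_t,\xi_t,y,z).
\]
The first term is nonnegative. Since $W_{yz}\leq(\eta L)^{-\alpha}$, the three facts above give
\[
V'(t)\geq-C_qL^{-\alpha}\kappa_6^t\geq-C_qL^{-\alpha}U(qL)^{3/2},\qquad V(1)\leq U(qL).
\]

At $t=0$ the blocks are independent, so $V(0)\geq U(L)\sum_am_a^4$, where $m_a=\min_{\Lambda_a}\xi_0$. We have $W_{xy}\geq(3L)^{-\alpha}$ for $x\in\Lambda_a$ and $y\in\Lambda_{a\pm2}$. Thus \eqref{chilower} yields $\sum_am_a\geq cq^\alpha$, and Jensen's inequality gives $\sum_am_a^4\geq cq^{4\alpha-3}$. Combining these bounds and dividing by $(qL)^{2\alpha}$, we arrive at
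\[
\lambda(qL)+C_q\,\lambda(qL)^{3/2}\geq c\,q^{2\alpha-3}\lambda(L),
\]
where $c$ does not depend on $q$. As $\alpha>3/2$, we can fix $q$ with $cq^{2\alpha-3}\geq2$. Then $\lambda(qL)\geq\min\{\lambda(L),C_q^{-2}\}$. Hence $\lambda$ is bounded below along the powers of $q$, and the claim follows because $U$ is nondecreasing.

By monotonicity of $|u_4|$, the fourth cumulant of $L^{-\alpha/2}\sum_{x=0}^{L-1}\sigma_x$ in the infinite-volume state is at most $-\lambda(L)$. This cumulant is the integral in the statement, with $S^L$ in place of $S$. A scaling limit does not change if $L$ is replaced by its integer part. The Gaussian inequality and Lemma \ref{lem:two} provide an integrable majorant, and dominated convergence completes the proof.
\end{proof}

\section{Concluding Remarks}

For $3/2<\alpha<2$, every scaling limit of the critical Dyson model is reflection positive, M\"obius covariant and non-Gaussian. In particular $S_2(x,y)=A|x-y|^{-2\Delta}$ for some $A>0$, and the quotient $S_4(x_1,\dots,x_4)/(S_2(x_1,x_2)S_2(x_3,x_4))$ depends only on the cross-ratio of the four points. On the lattice, $G(x)$ is regularly varying with index $\alpha-2$.

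The main question left open is the uniqueness of the scaling limit. Our proof shows that the rescaled correlations change more and more slowly with $\log L$. It does not exclude a slow drift along a family of conformal theories, although no such family is expected to exist. The exponents which describe the approach to $\beta_c$ are also beyond the present method.

It would be interesting to treat the multidimensional models of \cite{ABEH}. With the Euclidean norm, their interaction has the same covariance as in \eqref{mobius}. However, we have used twice that the dimension is one: a circle has uniform tilings which look locally like the lattice, and the finite-size correction to the free energy is bounded. Both properties would need a substitute when $d\geq2$.

\end{document}
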